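# Testing Isomorphism of Bounded-Degree Graphs Requires Linearly Many Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Isomorphism can be tested with sublinearly many queries on several classes of bounded-degree graphs. For arbitrary bounded-degree graphs, Goldreich left the query complexity open, with lower bounds of $\tilde\Omega(n^{1/2})$ when one of the two graphs is known and $\tilde\Omega(n^{2/3})$ when neither is.

We prove that the complexity is $\Theta(n)$ in both cases, already for maximum degree three. We also prove that no constant gap makes the problem easier. For every $\varepsilon>0$, there are two regular graphs of degree $\mathrm{poly}(1/\varepsilon)$ such that no bijection preserves more than an $\varepsilon$ fraction of the edges, yet no algorithm with $o(n)$ queries has any advantage in telling them apart.

Sum-of-squares proofs that these two graphs are non-isomorphic need linear degree. The earlier bound of this kind had $1-10^{-14}$ in place of $\varepsilon$.

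## 1 Introduction

Suppose that we know a graph $H$ and can query the neighbor lists of a graph $G$. How much of $G$ must we read to decide whether it is a copy of $H$ or far from every copy? Often very little. Constantly many queries suffice for bounded-degree planar graphs [16], and $\tilde O(\sqrt n)$ suffice for almost every regular $H$ of constant degree [12]. Goldreich [9] determined the complexity for graphs with small components and left the general bounded-degree case open; see also [10].

We settle the general case. Call the *overlap* of two graphs with equally many vertices and edges the largest fraction of edges that a bijection between them can preserve.

**Theorem 1** (Informal corollary of Theorems 3, 5 and 8). *For every degree bound $d\ge3$ and every small enough constant proximity parameter, testing isomorphism takes $\Theta(n)$ queries, whether or not one graph is known in advance.*

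*Moreover, for every $\varepsilon>0$ there are regular graphs $H,H'$ of degree $\mathrm{poly}(1/\varepsilon)$ and overlap at most $\varepsilon$ such that distinguishing copies of $H$ from copies of $H'$ takes $\Omega(n)$ queries, and refuting $H\cong H'$ takes sum-of-squares degree $\Omega(n)$.*

Our construction shares an operation with the argument by which Haeupler, Hladík, Rozhoň, Tarjan and Tětek [15] prove bidirectional Dijkstra instance-optimal. They take two edges $u_1v_1,u_2v_2$ that an algorithm is unlikely to read and replace them by $u_1v_2,u_2v_1$. This *swap* leaves all degrees and all other list entries intact, but it changes the correct answer.

One swap cannot fool a tester, which may ignore a few edges. We need linearly many swaps, and then a random query hits one with constant probability. We therefore use graphs in which swaps can be *moved* by renaming vertices. They can be moved off any small linear number of queries, but they cannot be removed altogether.

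Three features of the result are worth pointing out. First, the two graphs are perfectly indistinguishable: the answers to a small linear number of queries have exactly the same distribution. The bound consequently holds for quantum algorithms too.

Second, the overlap is arbitrarily small. Hence $o(n)$ queries cannot approximate the overlap of two bounded-degree graphs within any fixed factor.

Finally, the proof is elementary. In particular, we do not need to show that any graph is robustly asymmetric, as was done in the closest earlier construction [17].

**Cubic graphs.** We begin in Section 4 with degree three and a small constant distance. This case already answers Goldreich's question. It combines known gadgets [7] with known expanding linear systems [6], although we are not aware of the conclusion having been drawn. The main new argument is the overlap bound in Section 5.

## 2 Related work

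### Testing isomorphism

The bounded-degree model is due to Goldreich and Ron [11]. Newman and Sohler [16] test isomorphism of hyperfinite graphs with constantly many queries. For graphs with components of polylogarithmic size, Goldreich [9] proves that the complexity is $\tilde\Theta(n^{1/2})$ with one known graph and $\tilde\Theta(n^{2/3})$ with two unknown graphs. These are the strongest lower bounds for the general problem that we know of. Goldreich and Tauber [12] show that $\tilde\Theta(\sqrt n)$ is the right answer for almost all known regular graphs.

The adjacency-matrix model behaves differently. There, both versions can be solved by reading a vanishing fraction of the input [8].

### Swaps and linear equations

**Swaps.** Besides [15], swaps are used in lower bounds for personalized PageRank [4]. In the study of isomorphism, the same operation is the twist of Cai, Fürer and Immerman [7]. We use their gadget in Section 4.

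**Linear systems.** Bogdanov, Obata and Trevisan [6] obtain linear query lower bounds from sparse systems in which every small set of equations is independent. Our Lemmas 2 and 4 follow this method. Tulsiani [19] uses constraints given by linear codes to obtain large integrality gaps.

The bipartite graph in Section 5, including the duplication of one side, follows the densest-subgraph construction of Bhaskara, Charikar, Guruswami, Vijayaraghavan and Zhou [5]. Their analysis concerns one dense subgraph. We need to control all edges under an arbitrary bijection.

### Robust isomorphism

O'Donnell, Wright, Wu and Zhou [17] apply the construction of [7] to random systems of equations. They obtain graphs of overlap less than $1-10^{-14}$ whose non-isomorphism requires sum-of-squares degree $\Omega(n)$. Theorem 8 lowers the overlap to any positive constant. Like their result, it relies on the lower bound of Grigoriev [13] and Schoenebeck [18].

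## 3 Preliminaries

**The query model.** Graphs are simple and undirected, with $n$ vertices and maximum degree at most a constant $d$. A *presentation* of a graph numbers its vertices and orders each neighbor list. A query asks for the degree of a given vertex or for its neighbor at a given position.

**Distance and testers.** Two graphs are *$\varepsilon$-far* if making them isomorphic takes at least $\varepsilon dn$ edge insertions and deletions. A bijection *preserves* an edge if it maps it to an edge. Two $d$-regular graphs of overlap $\omega$ are thus $(1-\omega)$-far.

An *$\varepsilon$-tester for $H$* accepts every presentation of $H$ and rejects every presentation of a graph $\varepsilon$-far from $H$, each with probability at least $2/3$. A tester for two unknown graphs gives a tester for every $H$, and $O(n)$ queries read the entire input. It therefore suffices to prove lower bounds with $H$ known.

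**Definition 1.** Graphs $H,H'$ are *$t$-indistinguishable* if there are distributions over presentations of $H$ and of $H'$ under which every fixed list of at most $t$ queries has the same distribution of answers.

Adaptivity does not help against such a pair. Once the random bits of an algorithm are fixed, a transcript occurs exactly when one fixed list of queries receives one fixed list of answers. An algorithm with at most $t$ queries therefore accepts with the same probability under both distributions. If the two graphs are also $\varepsilon$-far, every $\varepsilon$-tester for $H$ needs more than $t$ queries.

Adding equally many isolated vertices to both graphs preserves indistinguishability. It also preserves the overlap, since a bijection of the padded graphs, restricted to the ends of its preserved edges, extends to a bijection of the original graphs. Thus it is enough to construct examples for all large multiples of a constant.

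**Constraint systems.** Fix constants $k\ge3$ and $R\ge3$. A *system* has disjoint sets $X_1,\dots,X_k$ of $N$ variables each, and $M=RN$ constraints. Constraint $j$ contains one variable $v(j,i)\in X_i$ for each $i\in[k]$, and every variable lies in exactly $R$ constraints. To draw a *random system*, give each variable $R$ slots and choose, independently for each $i$, a uniform bijection $\sigma_i$ from the constraints to the slots of $X_i$.

Given a set $J$ of constraints, call $j\in J$ *loose in $J$* if at most two of its variables occur in other constraints of $J$.

**Lemma 2.** *There is $\delta=\delta(k,R)>0$ such that, for large $N$, a random system has both of the following properties with probability at least $3/4$.*

*(a) Every set $J$ of at most $\delta N$ constraints has at least $|J|/5$ loose members.*

*(b) No two variables occur together in three constraints.*

*Proof.* Let $\delta=(10eR\,2^{k+2})^{-5}$, and fix $J$ of size $1\le s\le\delta N$. Reveal its $ks$ variable occurrences one at a time. Call an occurrence a repeat if its variable has already appeared. Given the past, each occurrence is a repeat with probability at most $sR/(M-s)\le 2s/N$.

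If $J$ violates (a), more than $12s/5$ occurrences belong to variables that appear at least twice. At least half of these are repeats. The probability that some set of size $s$ violates (a) is therefore at most
$$\binom Ms\,2^{ks}\Big(\frac{2s}N\Big)^{6s/5}\le\Big(eR\,2^{k+2}(s/N)^{1/5}\Big)^s\le10^{-s}.$$
These bounds sum to at most $1/9$.

Three given constraints have the same variable in $X_i$ with probability at most $N^{-2}$. Hence (b) fails with probability at most $M^3k^2N^{-4}=O(1/N)$. ∎

**Codes.** Throughout, $\mathbb F$ is a finite field of characteristic two. The set $C\subseteq\mathbb F^k$ is a linear code whose projection to any two coordinates is a bijection onto $\mathbb F^2$. For an assignment $x$ of field elements to the variables, write
$$x[j]=(x_{v(j,1)},\dots,x_{v(j,k)}).$$

We will use the following observation twice.

> (★) If $j$ is loose in $J$, then $x[j]+c_j$ can be made equal to any vector in $\mathbb F^k$ by choosing $c_j\in C$ and changing only variables that occur in no other constraint of $J$.

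Indeed, choose $c_j$ to correct two coordinates that include the shared ones. Then correct each remaining coordinate using its own variable.

## 4 Warm-up: Cubic Graphs

In this section, every parameter of the construction switches a single swap on or off.

**Theorem 3.** *For all large $N$, there are two $\Omega(n)$-indistinguishable cubic graphs on $n=320N$ vertices with overlap at most $1-1/5760$. Consequently, for every $d\ge3$ and $\varepsilon\le1/(2000d)$, the query complexity of $\varepsilon$-testing isomorphism is $\Theta(n)$, with one known graph or with none.*

Take $k=3$, $R=20$, $\mathbb F=\mathbb F_2$ and $C=\{000,011,101,110\}$. Fix a system satisfying Lemma 2. For $b=(b_j)_{j\in[M]}$ with $b_j\in\mathbb F^3$, define $G_b$ as follows.

- Each constraint $j$ has a *gadget* with four *cores* $(j,a)$, $a\in C$, and six *ports* $(j,i,y)$, $i\in[3]$, $y\in\mathbb F$. Core $(j,a)$ is adjacent to the three ports $(j,i,a_i)$.
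- Each variable $v$ has two *rings* $(v,0)$ and $(v,1)$. Ring $(v,y)$ is a cycle on vertices $(v,y,j)$, one for each constraint $j$ containing $v$. Both rings use the same cyclic order.
- A *link* joins port $(j,i,y)$ to ring vertex $(v(j,i),\,y+b_{j,i},\,j)$.

The graph is cubic, with $16M$ vertices and $24M$ edges. Flipping $b_{j,i}$ swaps the two links at the ports $(j,i,0)$ and $(j,i,1)$.

Fix a numbering of the vertices and list each link last, with the other edges in a fixed order. The resulting presentations have two properties, which we state generally for reuse in Section 5.

**Definition 2.** A *swap family* is a family of presentations $G_b$ on a common vertex set, indexed by $b\in(\mathbb F^k)^M$, such that:

1. For each query there is a constraint $j$ such that the answer depends only on $b_j$.
2. If $b'_j=b_j+x[j]+c_j$ for all $j$, where $x$ is an assignment and $c\in C^M$, then $G_{b'}\cong G_b$.

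Property 1 is immediate for our graphs. For property 2, use the map
$$(j,a)\mapsto(j,a+c_j),\qquad (j,i,y)\mapsto(j,i,y+c_{j,i}),\qquad (v,y,j)\mapsto(v,y+x_v,j).$$

**Lemma 4.** *If the system satisfies Lemma 2(a), any two graphs in a swap family are $\lfloor\delta N\rfloor$-indistinguishable.*

*Proof.* We first claim that for $|J|\le\delta N$, the linear map
$$\Phi_J(x,c)=(x[j]+c_j)_{j\in J}$$
is onto. We use induction on $|J|$. Choose a loose $j\in J$, attain the desired values on $J\setminus\{j\}$, and then attain the desired value at $j$ by (★).

Now fix $b$, choose $x$ and $c$ uniformly, and let $b'_j=b_j+x[j]+c_j$. By property 2, $G_{b'}$ is a random presentation of the graph $G_b$. By property 1, the answers to any list of at most $\delta N$ queries are a fixed function of $(b'_j)_{j\in J}$, for a set $J$ of at most $\delta N$ constraints determined by the list. Since $\Phi_J$ is linear and onto, $(b'_j)_{j\in J}$ is uniform. The distribution of the answers therefore does not depend on $b$. ∎

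In particular, one can always rename the vertices so that $b'_j=0$ for all $j\in J$. All swaps then lie on unread edges, which is the situation in the proof of [15].

*Proof of Theorem 3.* **Choosing the swaps.** Say that $x$ *satisfies* $j$ if $x[j]+b_j\in C$. For uniform $b$ and fixed $x$, these events are independent and have probability $1/2$. By Hoeffding's inequality, some $x$ satisfies at least $3M/4$ constraints with probability at most $2^{3N}e^{-M/8}<1$. Fix $b$ for which there is no such $x$. By Lemma 4, $G_0$ and $G_b$ are $\Omega(n)$-indistinguishable.

**Recognizing gadgets.** Each gadget is a $K_4$ with every edge subdivided once, so each of its edges lies on a 6-cycle. There are no 6-cycles outside the gadgets. To see this, note that rings have length 20 and that at most one link joins a given gadget to a given ring. A cycle using links must therefore use at least four links, two paths of length at least two in gadgets, and two ring edges.

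Let $\pi$ be a bijection from $G_0$ to $G_b$ that fails to preserve $f$ edges. If $\pi$ preserves all edges of a gadget, it maps that gadget onto a gadget, cores to cores and ports to ports. It also maps each pair $\{(j,i,0),(j,i,1)\}$ to such a pair, since these are exactly the pairs of ports in a gadget with no common core.

**Reading off an assignment.** Call a variable $v$ *intact* if $\pi$ preserves the edges of its rings, the links at these rings, and the edges of all gadgets of constraints containing $v$. An unpreserved edge spoils at most three variables.

For intact $v$, the links force $\pi$ to send the ring vertices of $v$ to ring vertices. Hence each ring of $v$ is mapped onto a ring. Since pairs of ports are preserved, the two image rings belong to the same variable $v'$. Set $x_{v'}=y$ if ring $(v,0)$ is mapped to ring $(v',y)$. Distinct intact variables give distinct $v'$, so this is well defined. Extend $x$ arbitrarily.

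Suppose that all three variables of $j$ are intact, and let $\pi(j,000)=(j',a)$. In $G_0$, the ports adjacent to $(j,000)$ are linked to rings of the form $(v,0)$. In $G_b$, the ports adjacent to $(j',a)$ are linked to the rings $(v(j',i),a_i+b_{j',i})$. Thus $x[j']=a+b_{j'}$, and $x$ satisfies $j'$.

The map $j\mapsto j'$ is injective, so $x$ satisfies at least $M-3Rf$ constraints. It follows that $f>M/240$, which is a $1/5760$ fraction of the edges. Making the graphs isomorphic thus takes more than $M/120=n/1920$ insertions and deletions. Padding with isolated vertices gives the testing bound for all large $n$. ∎

## 5 Indistinguishable Graphs with Small Overlap

The preceding proof needs almost all edges to be preserved before it can recognize a gadget. We now handle bijections that preserve only a small fraction of them.

**Theorem 5.** *Let $k\ge64$ be a power of two and let $d=k^8$. For all large $N$, there are two $d$-regular bipartite graphs on $n=2k^{10}N$ vertices that are $\Omega_k(n)$-indistinguishable and have overlap at most $8/k$.*

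*Consequently, for every $\varepsilon>0$ there is a degree bound $\mathrm{poly}(1/\varepsilon)$ for which $(1-\varepsilon)$-testing isomorphism to a known graph requires $\Omega_\varepsilon(n)$ queries.*

Set
$$q=k^2,\qquad R=k^6,\qquad T=k^7.$$
Let $\mathbb F$ have $q$ elements, choose distinct $t_1,\dots,t_k\in\mathbb F$, and let
$$C=\{(\alpha+\beta t_i)_{i\in[k]}:\alpha,\beta\in\mathbb F\}.$$

A *cell* is a pair $(v,y)$ consisting of a variable and a field element. Given a system and $b\in(\mathbb F^k)^M$, the graph $G_b$ has the following vertices and edges.

- The *left vertices* are the pairs $(j,a)$ with $j\in[M]$ and $a\in C$.
- Each cell $(v,y)$ contains $T$ *right vertices* $(v,y,\tau)$, $\tau\in[T]$.
- The left vertex $z=(j,a)$ is adjacent to every vertex in each of the $k$ cells
$$\Gamma(z)=\{(v(j,i),\,a_i+b_{j,i}):i\in[k]\}.$$

Left degrees are $kT=d$. Each of the $R$ constraints containing $v$ contributes $q$ neighbors to $(v,y,\tau)$, so right degrees are $Rq=d$. Each side has $k^{10}N$ vertices.

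Changes to $b$ are again made of swaps. To add $\gamma\ne0$ to $b_{j,i}$, choose $e\in C$ with $e_i=\gamma$ and pair $(j,a)$ with $(j,a+e)$. For every pair and every $\tau$, swap the two edges leading to vertices $(v(j,i),\cdot,\tau)$.

Index the list of a left vertex by $(i,\tau)$. Divide the list of a right vertex into $R$ blocks of length $q$, one for each constraint containing its variable, and order each block by a fixed order of $C$. This gives property 1 of Definition 2. Property 2 is witnessed by the map
$$g_{x,c}:\quad (j,a)\mapsto(j,a+c_j),\qquad (v,y,\tau)\mapsto(v,y+x_v,\tau).\tag{1}$$

It remains to bound the overlap of $G_b$ and $G_0$. A preserved edge either keeps both ends on their sides or exchanges the sides. We treat the two kinds separately.

For the first kind, we forget most of the bijection and keep only one of constantly many labels for each right vertex. This leaves few enough possibilities for a union bound.

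A *label* is an element of $[k]\times\mathbb F$. For $a\in C$, let $L_a=\{(i,a_i):i\in[k]\}$. A *labeling* assigns a number $\varphi(w,\lambda)\ge0$ to each cell $w$ and label $\lambda$, subject to
$$\sum_\lambda\varphi(w,\lambda)\le1\quad\text{for each }w,\qquad \sum_w\varphi(w,\lambda)\le N\quad\text{for each }\lambda.\tag{2}$$
The *score* of a left vertex $z$ of $G_b$ is
$$s_\varphi(z)=\max_{a\in C}\ \sum_{w\in\Gamma(z)}\ \sum_{\lambda\in L_a}\varphi(w,\lambda)\in[0,k].$$

**Lemma 6.** *For a random system and an independent uniform $b$, with probability at least $1-e^{-N}$, every labeling has average score at most $6$.*

*Proof.* The constraints (2) have the incidence matrix of a bipartite graph, so they define a polytope with integral vertices. The average score is convex in $\varphi$. It therefore suffices to consider integral labelings, which give each cell at most one label and use each label at most $N$ times. There are at most $(kq+1)^{kqN}$ of them. Fix one.

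We first bound the expected score of a fixed left vertex $z$. The $k$ cells of $\Gamma(z)$ are independent, and the $i$-th is uniform in $X_i\times\mathbb F$. Fix $a\in C$, and let $p_i$ be the probability that the $i$-th cell has its label in $L_a$. At most $kN$ cells have a label in $L_a$, so
$$\sum_i p_i\le\frac{kN}{qN}=\frac1k.$$
The probability that five or more cells of $\Gamma(z)$ have labels in $L_a$ is at most $(\sum_i p_i)^5\le k^{-5}$. A union bound over the $k^4$ codewords gives $\Pr[s_\varphi(z)\ge5]\le1/k$. The score is an integer, and hence
$$\mathbb E\,s_\varphi(z)\le4+k\cdot\frac1k=5.$$

Let $Z_j$ be the average of $s_\varphi(j,a)$ over $a\in C$, and let $Z=\sum_jZ_j$. Then $\mathbb EZ\le5M$. Exchanging two values of one bijection $\sigma_i$ affects only two of the $Z_j$, each by at most one. Changing one $b_j$ changes $Z$ by at most $k$.

Reveal the values of $\sigma_1,\dots,\sigma_k$ one at a time, and then reveal $b_1,\dots,b_M$. The uniform completions of two possible next values of $\sigma_i$ can be coupled to differ by one exchange. The Doob martingale of $Z$ therefore has $kM$ differences bounded by $2$, followed by $M$ differences bounded by $k$. The squares of these bounds sum to at most $2k^2M$. Azuma's inequality gives
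$$\Pr[Z>6M]\le\exp\Big(-\frac M{4k^2}\Big)=\exp(-k^4N/4).$$
The number of integral labelings is at most $\exp(k^3N\ln(k^3+1))$. Since $k/4-\ln(k^3+1)\ge1$ for $k\ge64$, the lemma follows by a union bound. ∎

For the second kind of preserved edge, we use that the two sides look different. Right vertices come in large groups with identical neighborhoods, and left vertices do not.

**Lemma 7.** *Suppose that the system satisfies Lemma 2(b). If $A$ is a set of at most $T$ left vertices of $G_0$ and $B$ is a set of at most $kT$ right vertices, then at most $2T^2$ edges join $A$ to $B$.*

*Proof.* For a cell $w$, let $A_w=\{z\in A:w\in\Gamma(z)\}$. We claim that $|A_w\cap A_{w'}|\le2$ for distinct cells. If their variables lie in the same part $X_i$, the intersection is empty. Otherwise, at most two constraints contain both variables, and in each of them the two field elements determine the codeword.

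By inclusion–exclusion, any $k$ distinct cells satisfy
$$\sum_w|A_w|\le|A|+2\binom k2\le2T.$$
The number of edges between $A$ and $B$ is $\sum_w|B\cap w|\cdot|A_w|$, summed over all cells. The coefficients $|B\cap w|$ are at most $T$ and sum to at most $kT$. This sum is thus at most $T$ times the sum of the $k$ largest values $|A_w|$, which is at most $2T^2$. ∎

*Proof of Theorem 5.* For large $N$, fix a system and $b$ satisfying both Lemma 2 and Lemma 6. By Lemma 4, $G_b$ and $G_0$ are $\Omega_k(n)$-indistinguishable. Let $\pi$ be any bijection from $G_b$ to $G_0$, and let $m=kTn/2$ be the number of edges.

**Edges that keep their sides.** Give the right vertex $(v,y,\tau)$ of $G_0$ the label $(i,y)$, where $v\in X_i$. Every label is used $NT$ times, and all neighbors of a left vertex $(j,a)$ of $G_0$ have labels in $L_a$.

For a cell $w$ of $G_b$, let $\varphi(w,\lambda)$ be the fraction of its vertices that $\pi$ maps to right vertices with label $\lambda$. Since $\pi$ is injective, $\varphi$ satisfies (2).

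Suppose that $\pi$ maps a left vertex $z$ to a left vertex $(j,a)$. An edge at $z$ can be preserved only if its other end is mapped to a vertex with label in $L_a$. At most $Ts_\varphi(z)$ edges at $z$ qualify. By Lemma 6, the number of preserved edges of this kind is at most $6Tn/2=6m/k$.

**Edges that exchange their sides.** The edges of $G_b$ are partitioned into complete bipartite graphs, one for each cell. Each joins the $T$ vertices of the cell to their $kT$ common neighbors, and so has $kT^2$ edges.

Fix a cell. Let $A$ consist of those images of its vertices that lie on the left of $G_0$. Let $B$ consist of those images of their neighbors that lie on the right. Every preserved edge at this cell that exchanges its sides is mapped to an edge between $A$ and $B$. By Lemma 7, there are at most $2T^2$ of these. Summing over cells gives at most $2m/k$ edges.

Altogether, $\pi$ preserves at most $8m/k$ edges. For the statement about testing, take the least admissible $k\ge16/\varepsilon$ and pad with isolated vertices. ∎

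### 5.1 Remarks on the statement

**The degree must grow.** By Vizing's theorem, every $d$-regular graph has a matching containing at least a $1/(d+1)$ fraction of its edges. Aligning two such matchings shows that the overlap is always at least $1/(d+1)$. The degree in Theorem 5 is therefore optimal up to the exponent of the polynomial.

**Instance optimality.** Let $H,H'$ be $t$-indistinguishable and far apart. Every correct tester for $H$ makes at least $t/10$ queries in expectation on the random presentation of $H$. Otherwise, by Markov's inequality, it accepts within $t$ queries with probability at least $2/3-1/10$. The same would then hold for $H'$, a contradiction. On our graphs, reading the entire input is thus optimal up to a constant factor even against testers tailored to the isomorphism class. This is the unlabeled notion of instance optimality studied in [3, 14].

**Quantum queries.** The acceptance probability of a quantum algorithm with $t$ queries is a polynomial of degree at most $2t$ in the indicators of the query answers [2]. Its expectation is the same for two $2t$-indistinguishable graphs. The lower bounds in Theorems 3 and 5 therefore hold for quantum testers.

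## 6 A Lower Bound for Sum-of-Squares

We finish by showing that the same pair defeats the sum-of-squares hierarchy. For graphs $H,H'$, introduce a variable $P_{uw}$ for each $u\in V(H)$ and $w\in V(H')$. The *isomorphism axioms* require the following polynomials to vanish:
$$P_{uw}^2-P_{uw},\qquad \sum_wP_{uw}-1,\qquad \sum_uP_{uw}-1,\qquad P_{uw}P_{u'w'}.$$
The last axiom is included whenever exactly one of $uu'$ and $ww'$ is an edge.

A *pseudoexpectation of degree $D$* is a linear functional $\tilde{\mathbb E}$ on polynomials of degree at most $D$ such that
$$\tilde{\mathbb E}1=1,\qquad \tilde{\mathbb E}f^2\ge0,\qquad \tilde{\mathbb E}[fp]=0\quad\text{for every axiom }p,$$
whenever the products have degree at most $D$. Its existence rules out a sum-of-squares refutation of degree $D$.

**Theorem 8.** *The graphs $G_0,G_b$ of Theorem 5, whose overlap is at most $8/k$, admit a pseudoexpectation of degree $\Omega_k(n)$ for the isomorphism axioms.*

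A *refutation of width $W$* of a linear system over $\mathbb F_2$ derives $0=1$ by repeatedly adding two equations, with at most $W$ unknowns in every equation used. We use the following known result.

**Theorem 9** (Grigoriev [13], Schoenebeck [18]). *Suppose that a linear system over $\mathbb F_2$ has at most $W$ unknowns per equation and no refutation of width $W$. Then there is a linear functional $\tilde{\mathbb E}$ on real functions of the unknown bits of multilinear degree at most $W/2$ such that:*

1. *$\tilde{\mathbb E}1=1$, and $\tilde{\mathbb E}f^2\ge0$ whenever $\deg f\le W/4$.*
2. *$\tilde{\mathbb E}[f\cdot\mathbf 1_{e\text{ fails}}]=0$ whenever $e$ is an equation with $r$ unknowns and $\deg f+r\le W/2$.*

*Proof of Theorem 8.* Fix bases of $\mathbb F$ and $C$ over $\mathbb F_2$. Write the conditions
$$x[j]+c_j=b_j\qquad(j\in[M])\tag{3}$$
as equations in the bits of $x$ and $c$. Each constraint contributes $O_k(1)$ equations in $O_k(1)$ unknowns.

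**Width.** Consider the sum of a nonempty set of these equations. Let its *support* $J$ be the set of constraints that contribute to it. We claim that if $|J|\le\delta N$, the sum contains at least $|J|/5$ unknowns.

The contribution of $j\in J$ is a nonzero $\mathbb F_2$-linear functional of $x[j]+c_j$. If $j$ is loose, (★) lets us change this contribution without changing the others. The sum therefore contains a bit of $c_j$ or a bit of a variable that occurs only in $j$. These bits are distinct for different $j$, so the claim follows from Lemma 2(a). The argument from here is the usual one for width [1].

Regard each line of a refutation as the sum of a set of initial equations. The last line is a nonempty sum with no unknowns, so its support is larger than $\delta N$. The first line with support larger than $\delta N/2$ has support at most $\delta N$, and hence more than $\delta N/10$ unknowns. Theorem 9 thus applies with $W=\lfloor\delta N/10\rfloor$.

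**Substitution.** Replace $P_{uw}$ by the indicator that the map $g_{x,c}$ in (1) sends $u$ to $w$. This is a function of $O_k(1)$ bits. Since $g_{x,c}$ is a bijection for all $x,c$, the first three kinds of axioms become identically zero.

Consider an axiom $p=P_{uw}P_{u'w'}$ that does not become identically zero. Then $u$ and $w$ belong to the same constraint or variable, and so do $u'$ and $w'$. One of the pairs $uu'$, $ww'$ is an edge, so these are a constraint $j$ and one of its variables. Whenever (3) holds for $j$, the map $g_{x,c}$ preserves adjacency and non-adjacency between the corresponding vertices, and so $p=0$. If $e_1,\dots,e_r$ are the equations of $j$, we obtain the identity
$$p=\sum_{h=1}^r\Big(p\prod_{h'<h}\mathbf 1_{e_{h'}\text{ holds}}\Big)\,\mathbf 1_{e_h\text{ fails}}.$$
Each factor in parentheses has degree $O_k(1)$. Composing the substitution with the functional of Theorem 9 therefore gives a pseudoexpectation of degree $\Omega_k(W)=\Omega_k(n)$. ∎

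## Open problems

The smallest overlap of two $\Omega(n)$-indistinguishable $d$-regular graphs lies between $1/(d+1)$ and $8d^{-1/8}$ for the degrees covered by Theorem 5. We do not know the right exponent. It would also be good to have a structural description of the graphs $H$ that can be tested with $o(n)$ queries.
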